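\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Rec}[equation]{Recollection}
\newtheorem{Rem}[equation]{Remark}

\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Germ}{Germ}
\DeclareMathOperator{\Sys}{Sys}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
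\DeclareMathOperator{\Idem}{Idem}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\StMod}{\mathbf{StMod}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\EE}{\mathbb{E}_\infty}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\unit}{\mathbf{1}}

\begin{document}
\title[The \'etale site of the stable module category]{Descent and the big \'etale site of the stable module category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic $p$, and let $G$ be a finite group or, more generally, a discrete group in the hierarchy $\mathrm H\Phi_k$. We classify all separable commutative algebras in the big stable module category of $G$, without assuming compactness, dualizability or finite degree. They correspond to compatible systems of \'etale schemes, localized at generization-closed subsets, over the projective spaces attached to the elementary abelian $p$-subgroups of $G$. This is the counterpart in modular representation theory of Neeman's theorem for Noetherian schemes. As an application, we exhibit separable algebras which cannot be assembled from subgroups, \'etale extensions of the cohomology ring and smashing localizations by taking tensor products and direct factors.
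\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a group and $k$ a field of characteristic $p>0$. A commutative algebra in a tensor triangulated category is \emph{separable} if its multiplication splits as a map of bimodules. Since the work of Balmer \cite{Bal11}, such algebras have served as the \'etale maps of tensor triangular geometry. The stable module category $\StMod(kG)$ has three evident sources of them. A subgroup $H$ of finite index gives the permutation algebra $k(G/H)$. Every smashing localization is given by a separable algebra. Finally, \'etale extensions of localizations of the cohomology ring lift to separable algebras. Those of the last two kinds are rarely compact.

The model for a classification is a theorem of Neeman \cite{Nee18}: every separable commutative algebra in the big derived category of a Noetherian scheme $X$ is a smashing localization of the algebra defined by a separated \'etale map $U\to X$. Balmer \cite{Bal15} and Balmer--Carlson \cite{BC18} asked what the corresponding \'etale topology is in modular representation theory. The published answers concern dualizable algebras and groups of $p$-rank one \cite{BC18,NP24}, together with finite covers \cite{Mat16}. G\'omez and Pol \cite{GP26} use descent to treat dualizable algebras of finite degree for some infinite groups, such as $\mathrm{SL}_2(\mathbb Z)$ and $\mathbb Z/p^\infty$.

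We answer the question in Neeman's generality. For an elementary abelian $p$-group $E$, let $\PP(E)$ be the projective space defined by the polynomial subalgebra of $H^*(E;k)$ generated by the Bocksteins. An \emph{\'etale germ} over $\PP(E)$ is a separated \'etale $\PP(E)$-scheme of finite type, considered in a neighbourhood of a chosen generization-closed subset. A \emph{$G$-system} assigns an \'etale germ $Z_E$ over $\PP(E)$ to each elementary abelian $p$-subgroup $E\subseteq G$. The assignment is equivariant for conjugation, $E$ acts trivially on $Z_E$, and
\[
Z_{E'}|_{\PP(E)}\cong (Z_E)^{E'}\qquad\text{whenever }E\subseteq E'.
\]
See Definition~\ref{def-system} for details. Our main result is the following, which is Theorem~\ref{thm-main}.

\begin{thmx}\label{thmA}
Let $k$ be a field of characteristic $p$ and $G$ an $\mathrm H\Phi_k$-group; for instance, a finite group, or a group with a finite-dimensional classifying space for proper actions. Then the category of all separable commutative algebras in $\StMod(kG)$ is anti-equivalent to the category of $G$-systems.
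\end{thmx}

Neeman's argument does not transfer to this setting, since it relies on the residue fields of a scheme. Cochain algebras have at best noncommutative substitutes for these. We use instead a structure that is absent in algebraic geometry: the Steenrod operations on an $\EE$-algebra force its support to contain the generic point of some $\PP(E)$.

\subsection{Methodology}
By the descent theorem of \cite{GP26}, it suffices to treat an elementary abelian group $E$. Embed $E$ in a torus $T$ of the same rank. The cochains on $BT$ define a sheaf of even periodic $\EE$-rings on $\PP(E)$, and we let $\cD$ be its category of quasi-coherent modules. The first step is an analogue of Neeman's theorem for this sheaf, valid at all primes; see Theorem~\ref{thm-torus}.

\begin{thmx}\label{thmB}
The separable commutative algebras in $\cD$ are anti-equivalent to the \'etale germs over $\PP(E)$.
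\end{thmx}

\subsection{Monodromy}
Since $E$ is abelian, it acts on every algebra $A$ in $\StMod(kE)$ by automorphisms. We call this action the monodromy. Theorem~\ref{thmB} accounts for the algebras with trivial monodromy. In general, $A$ is a product of factors on which some quotient $E/H$ acts freely, and we call such a factor \emph{pure of type $H$}. The second step shows that free monodromy confines the support, and leads to the following description; see Propositions~\ref{prop-hom} and~\ref{prop-twist}.

\begin{thmx}\label{thmC}
Restriction to $H$ induces an anti-equivalence between the separable commutative algebras in $\StMod(kE)$ that are pure of type $H$ and the \'etale germs over $\PP(H)$ with a free action of $E/H$.
\end{thmx}

\subsection{Further applications}
The permutation algebra $k(E/H)$ corresponds to the trivial $E/H$-torsor over $\PP(H)$. Nontrivial torsors, such as Artin--Schreier covers of an affine line, give twisted forms of it. These show that the literal translation of Neeman's theorem is false (Example~\ref{ex-exotic}). We also deduce that every separable commutative algebra has finite degree when $G$ is finite, and that every one is dualizable when $G$ has $p$-rank one. Finally, we extend the classification to the homotopy category of projective modules.

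\subsection{Relation to other work}
The shape of Theorem~\ref{thmA} is modelled on \cite{Nee18}. Descent from $E$ to a torus is due to Mathew, as is the Euler characteristic count in Proposition~\ref{prop-local}; he used both to compute Galois groups \cite{Mat16}. Naumann and Pol \cite{NP24} classified dualizable separable algebras over regular even periodic rings in which $2$ is invertible, using residue rings as we do. The passage between triangulated and $\infty$-categorical separable algebras is from \cite{Ram23,NP24}. The control of supports by Steenrod operations goes back to Serre \cite{Ser65}. For infinite groups, the one input we need is the descent theorem of \cite{GP26}.

We work only over a field, and we do not treat the derived category of permutation modules; see Question~\ref{question}.

\subsection{Outline of the document}
Section~\ref{sec-sep} collects facts on separable algebras, and Section~\ref{sec-germs} introduces \'etale germs. Section~\ref{sec-cochains} sets up the cochain algebras and the use of Steenrod operations. Theorems~\ref{thmB}, \ref{thmC} and~\ref{thmA} are proved in Sections~\ref{sec-torus}, \ref{sec-monodromy} and~\ref{sec-descent}, respectively. Section~\ref{sec-app} contains the applications.

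\subsection{Conventions}
\begin{enumerate}
\item Throughout, $k$ is a field of characteristic $p>0$ and $E$ is a finite elementary abelian $p$-group.
\item We write $k^X$ for the $\EE$-ring of cochains on a space $X$. For a finite $G$-set $X$, we write $k(X)$ for the algebra of functions on $X$, viewed in $\StMod(kG)$.
\item A geometric point of a scheme is a point together with a separable closure of its residue field.
\item For the class $\mathrm H\Phi_k$ and the stable module category of its members we refer to \cite[Sections 2 and 3]{GP26}.
\end{enumerate}

\section{Recollection on separable algebras}\label{sec-sep}

Let $\cC$ be a presentably symmetric monoidal stable $\infty$-category. We write $\Sep(\cC)$ for the $\infty$-category of separable commutative algebras in $\cC$, and $\Idem(B)$ for the set of idempotents in $\pi_0$ of a commutative algebra $B$.

\begin{Rec}\label{rec-sep}
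Separable commutative algebras in the homotopy category of $\cC$ lift uniquely to $\cC$. If $A$ is separable and $B$ is any commutative algebra, then $\Map(A,B)$ is discrete \cite[Theorem B]{Ram23}. In particular, $\Sep(\cC)$ is an ordinary category. Moreover, the functor $\Sep(-)$ preserves limits \cite[Section 6]{NP24}.
\end{Rec}

\begin{Rec}\label{rec-equalizer}
If $A$ is separable, the multiplication $A\otimes A\to A$ is the projection onto a direct factor. Hence two algebra maps $f,g\colon A\to B$ determine a decomposition $B\simeq B_{f=g}\times B_{f\ne g}$, compatible with base change. A map $B\to B'$ equalizes $f$ and $g$ precisely when it factors through $B_{f=g}$. Similarly, a map $f\colon A\to B$ determines a direct factor of $A\otimes B$ equivalent to $B$, which we call the \emph{graph} of $f$.

Separability passes to tensor products, finite products, direct factors and base change. An algebra that is separable over a separable algebra is separable.
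\end{Rec}

\begin{Rec}\label{rec-tower}
The \emph{splitting tower} of $A\in\Sep(\cC)$ consists of the direct factors $A^{[n]}$ of $A^{\otimes n}$ on which the $n$ canonical maps from $A$ are pairwise distinct \cite{Bal14}. It commutes with base change, and
\[
A\otimes A^{[n]}\simeq (A^{[n]})^{\times n}\times A^{[n+1]}.
\]
The \emph{degree} of $A$ is the supremum of those $n$ with $A^{[n]}\neq0$.
\end{Rec}

\begin{Lem}\label{lem-factor}
Let $B\to C$ be a map of commutative algebras, with $B$ separable and $C$ dualizable in $\cC$. Then $C\otimes_BC$ is dualizable in $\cC$. If the multiplication $C\otimes_BC\to C$ is an equivalence, then $C$ is a direct factor of $B$.
\end{Lem}

\begin{proof}
Every $B$-module $M$ is a retract of $B\otimes M$. Thus $C$ is dualizable over $B$, and $C\otimes_BC$ is a retract of $C\otimes C$. Suppose that the multiplication is an equivalence, and let $I$ be the fibre of $B\to C$. Then $C\otimes_BI=0$. The $B$-linear dual $C^\vee$ is a $C$-module, so $C^\vee\otimes_BI=0$, and every $B$-linear map $C\to\Sigma I$ vanishes. Therefore $B\simeq I\oplus C$, and the projection onto $C$ is given by an idempotent of $B$.
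\end{proof}

We need two facts from graded algebra. The first is the graded form of a result of Villamayor and Zelinsky \cite{VZ66}.

\begin{Lem}\label{lem-findim}
A separable graded algebra over a graded field is finite-dimensional. Commutativity is not assumed.
\end{Lem}

\begin{proof}
Write a separability element as $\sum_i a_i\otimes b_i$, with the $b_i$ homogeneous and linearly independent. Then $\sum a_ib_i=1$ and $\sum aa_i\otimes b_i=\sum a_i\otimes b_ia$ for all $a$. Applying linear forms to the second factor shows that $aa_i$ lies in the span of the $a_j$. Hence $a=\sum aa_ib_i$ lies in the span of the products $a_jb_i$.
\end{proof}

\begin{Lem}\label{lem-parity}
Let $F_*$ be an evenly graded commutative $\Fp$-algebra and $N$ a graded-commutative $F_*$-algebra. Let $e\in N\otimes_{F_*}N$ be an idempotent of degree zero which maps to $1$ under multiplication. If $u\in N$ has odd degree and $e\,(u\otimes1-1\otimes u)=0$, then $u=0$.
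\end{Lem}

\begin{proof}
Give $N\otimes_{F_*}N$ a $\mathbb Z/2$-grading by the parity of the first factor, and write $e=e_0+e_1$ accordingly. Elements of total degree zero commute, so $e=e^p=e_0^p+e_1^p$. If $p=2$, then $e_1^2$ has parity $0$. If $p$ is odd, then $e_1$ is a sum of commuting elements of square zero, so $e_1^p=0$. In both cases $e$ has parity $0$.

The elements $e(u\otimes1)$ and $e(1\otimes u)$ are therefore equal and of different parities, so both vanish. Multiplying gives $u=0$.
\end{proof}

\begin{Cor}\label{cor-field}
Let $R$ be an $\EE$-ring with $\pi_*R=F[v^{\pm1}]$, where $F$ is a field of characteristic $p$ and $v$ has degree $2$. If $A$ is a separable commutative $R$-algebra, then $\pi_*A=L[v^{\pm1}]$ for a finite \'etale $F$-algebra $L$.
\end{Cor}

\begin{proof}
By the K\"unneth formula, $\pi_*A$ is separable over $\pi_*R$. It is finite-dimensional by Lemma~\ref{lem-findim}, and it is even by Lemma~\ref{lem-parity} applied to the separability idempotent.
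\end{proof}

\section{\'Etale germs}\label{sec-germs}

In this section $P$ is a projective space over $k$, with function field $F$. For a geometric point $\xi$ of $P$, the strict henselization $\cO^{\sh}_\xi$ is a regular local domain. We write $F_\xi$ for its fraction field.

\begin{Def}
An \emph{\'etale germ} over $P$ is a pair $(U,Z)$, where $U\to P$ is separated, \'etale and of finite type, and $Z\subseteq U$ is closed under generization. A morphism $(U,Z)\to(U',Z')$ is a $P$-morphism $V\to U'$ that is defined on an open neighbourhood $V$ of $Z$ and carries $Z$ into $Z'$. Two such morphisms are identified if they agree near $Z$. We write $\Germ(P)$ for this category, and abbreviate $(U,Z)$ to $Z$.
\end{Def}

\begin{Rem}
The set $Z$ is the intersection of its open neighbourhoods. Germs have finite disjoint unions and finite products, and they can be pulled back along linear maps. The diagonal of a germ is open and closed, hence so is the fixed locus of any automorphism. An action of a finite group is called \emph{free} if the fixed locus of every nontrivial element is empty.
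\end{Rem}

\begin{Not}
The scheme $U$ is the disjoint union of its irreducible components, and we may discard those that miss $Z$. Then $Z$ contains the generic fibre of $U$, which is $\Spec L_Z$ for a finite \'etale $F$-algebra $L_Z$. Let $Z(\xi)$ be the finite set of lifts of $\xi$ to $U$ that land in $Z$. Each lift extends uniquely to a section over $\cO^\sh_\xi$, so we may regard
\[
Z(\xi)\subseteq\Hom_F(L_Z,F_\xi).
\]
\end{Not}

These data determine the germ, in the following sense.

\begin{Lem}\label{lem-germs}
\begin{enumerate}
\item Morphisms $Z\to Z'$ correspond bijectively to $F$-algebra maps $f\colon L_{Z'}\to L_Z$ such that $f^*Z(\xi)\subseteq Z'(\xi)$ for all $\xi$.
\item Let $L$ be a finite \'etale $F$-algebra, and let $\Sigma_\xi\subseteq\Hom_F(L,F_\xi)$ be given for all $\xi$, with equality when $\xi$ is generic. Suppose that every map $\cO^\sh_\xi\to\cO^\sh_{\xi'}$ over $P$ carries $\Sigma_\xi$ into $\Sigma_{\xi'}$. Then there is a germ $Z$ with $L_Z=L$ and $Z(\xi)=\Sigma_\xi$ for all $\xi$.
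\end{enumerate}
\end{Lem}

\begin{proof}
(1) A morphism is determined by its generic fibre, because $U'$ is separated. Conversely, given $f$, let $W\subseteq U\times_PU'$ be the union of the components whose generic points lie on the graph of $f$. The map $W\to U$ is separated, \'etale and birational, hence an open immersion. For $z\in Z(\xi)$, the pair $(z,f^*z)$ is a section of $U\times_PU'$ over $\cO^\sh_\xi$ whose generic point lies in $W$, so the whole section lies in $W$. Thus $W$ is a neighbourhood of $Z$, and $W\to U'$ carries $Z$ into $Z'$.

(2) Let $\overline U$ be the normalization of $P$ in $L$, which is finite over $P$, and let $U\subseteq\overline U$ be its \'etale locus. By normality, every map $L\to F_\xi$ extends to a section of $\overline U$ over $\cO^\sh_\xi$. The base change of $\overline U$ to $\cO^\sh_\xi$ is normal and the section is one of its irreducible components, so it is a connected component. Hence it lies in $U$, and $U(\xi)=\Hom_F(L,F_\xi)$.

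The set $\Sigma_\xi$ is stable under the automorphisms of $\cO^\sh_\xi$. Therefore the sets $\Sigma_\xi$ are the geometric points of a subset $Z\subseteq U$. The section through a point of $Z$ passes through all generizations of that point, so the hypothesis implies that $Z$ is closed under generization.
\end{proof}

\section{Cochains and Steenrod operations}\label{sec-cochains}

\begin{Not}
For a character $\chi\colon E\to\Fp$, let $u_\chi\in H^1(E;k)$ be the corresponding class and $x_\chi\in H^2(E;k)$ its Bockstein. The $x_\chi$ generate a polynomial algebra $S_E\subseteq H^*(E;k)$, and we set $\PP(E)=\Proj S_E$. For $H\subseteq E$, the linear subspace $\PP(H)\subseteq\PP(E)$ is cut out by the $x_\chi$ with $\chi|_H=0$. Note that $\PP(1)$ is empty.

A point of $\PP(E)$ is \emph{interior} if no $x_\chi$ with $\chi\ne0$ vanishes there. Each point is interior to a unique $\PP(H)$. A subscript $\eta$ denotes localization at the generic point, that is, inversion of all nonzero homogeneous elements of $S_E$.
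\end{Not}

\begin{Rec}\label{rec-stmod}
The category $\cT_E=\StMod(kE)$ is the localization of $\Mod(k^{BE})$ away from those modules on whose homotopy all $x_\chi$ act locally nilpotently \cite[Section 9]{Mat16}. For $\chi\neq0$, the cofibre $\unit/x_\chi$ is a shift of the cochains on a circle rotated through $\chi$. It is thus an extension of two shifts of $k(E/\ker\chi)$.
\end{Rec}

\begin{Cons}\label{cons-B}
Let $U$ be an affine scheme that is \'etale over the open set $x_\chi\neq0$ of $\PP(E)$. By \cite[Theorem 7.5.0.6]{HA}, it determines an \'etale algebra $\cB_U$ over $k^{BE}[x_\chi^{-1}]$. These algebras form an \'etale sheaf. Taking finite limits over affine covers defines $\cB_U$ for every separated \'etale $U$ of finite type. For a germ $(U,Z)$ we set
\[
\cB_Z=\colim_{Z\subseteq V\subseteq U}\cB_V ,
\]
where $V$ runs over the open neighbourhoods of $Z$.

Products of neighbourhoods are cofinal among the neighbourhoods of $Z\times Z'$, by compactness of the constructible topology. Hence $\cB_Z\otimes\cB_{Z'}\simeq\cB_{Z\times Z'}$. As the diagonal is open and closed, $\cB_Z$ is separable. We obtain a functor $\Germ(\PP(E))^\op\to\Sep(\cT_E)$, which is compatible with restriction along injective homomorphisms.
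\end{Cons}

\begin{Rec}\label{rec-torus}
Choose a torus $T$ whose $p$-torsion subgroup is $E$, and put $\overline T=T/E$. Restriction identifies $H^*(BT;k)$ with $S_E$. Let $\cD$ be the localization of $\Mod(k^{BT})$ defined as in Recollection~\ref{rec-stmod}. Construction~\ref{cons-B} applies to $\cD$ and gives algebras $\cO_Z\in\Sep(\cD)$. The base change $\cD\to\cT_E$ sends $\cO_Z$ to $\cB_Z$.

The group $\overline T$ acts on $BE$ with homotopy orbits $BT$. The $k^{BT}$-module $k^{BE}$ is free of finite rank, and the Eilenberg--Moore theorem gives
\begin{equation}\label{eq-galois}
k^{BE}\otimes_{k^{BT}}k^{BE}\simeq k^{\overline T\times BE}.
\end{equation}
Faithfully flat descent then yields $\cD\simeq\cT_E^{h\overline T}$; see \cite[Section 9]{Mat16}.
\end{Rec}

\begin{Rec}
The homotopy groups of an $\EE$-$\Fp$-algebra carry natural additive operations $P^s$ and $\beta P^s$ satisfying the Cartan formula \cite{May70}. For $p=2$, read $Sq^{2s}$ and $Sq^{2s+1}$. On $\Fp$-cochains these are the Steenrod operations, and on a discrete algebra $P^0$ is the Frobenius. In particular, $\beta P^0u_\chi=x_\chi$.
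\end{Rec}

\begin{Lem}\label{lem-serre}
Let $B$ be an $\EE$-algebra over $k^{BT}$ with $B_\eta=0$. Then some product of classes $x_\chi$ with $\chi\ne0$ vanishes in $\pi_*B$.
\end{Lem}

\begin{proof}
The kernel $I$ of $S_E\to\pi_*B$ is a nonzero homogeneous ideal, stable under the $P^s$. Write $S_E=k\otimes S_0$ with $S_0=H^*(BT;\Fp)$, and fix a monomial basis of $S_0$. The operation $P^0$ raises coefficients to the $p$-th power. Choose a nonzero homogeneous $f\in I$ involving as few monomials as possible, and with one coefficient equal to $1$. Then $P^0f-f\in I$ involves fewer monomials, so it vanishes and $f\in S_0$.

Thus $I\cap S_0$ is a nonzero homogeneous ideal stable under the Steenrod powers. By Serre's theorem \cite[Section 2]{Ser65}, such an ideal contains a product of nonzero linear forms.
\end{proof}

\begin{Cor}\label{cor-detect}
Let $B$ be a commutative algebra in $\cT_E$. If $(\res_HB)_\eta=0$ for every nontrivial $H\subseteq E$, then $B=0$.
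\end{Cor}

\begin{proof}
By induction on $|E|$, the restriction of $B$ to every proper subgroup vanishes. Hence $B/x_\chi=0$ for all $\chi\ne0$ by Recollection~\ref{rec-stmod}, so these classes are invertible in $\pi_*B$. A product of them is zero by Lemma~\ref{lem-serre}.
\end{proof}

\section{Separable algebras over the torus}\label{sec-torus}

The goal of this section is Theorem~\ref{thmB}. We assume $E\neq1$, write $P=\PP(E)$, and keep the notation of Section~\ref{sec-germs}.

\begin{Cons}
For a geometric point $\xi$, let $R_\xi$ be the colimit of the $\cO_W$ over the affine \'etale neighbourhoods $W$ of $\xi$. This is an $\EE$-ring with $\pi_*R_\xi=\cO^\sh_\xi[v^{\pm1}]$. For $M\in\cD$, put $M_\xi=M\otimes R_\xi$.

Choose a regular system of parameters $y_1,\dots,y_d$ for the maximal ideal $\fm$, and let $\kappa=R_\xi/(y_1,\dots,y_d)$ be the iterated cofibre. For an $R_\xi$-module $M$, we call $\kappa_*M=\pi_*(\kappa\otimes_{R_\xi}M)$ the \emph{fibre} of $M$. It is a vector space over the graded field $\pi_*\kappa$. We write $n_0(M)$ and $n_1(M)$ for the dimensions of its even and odd parts.
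\end{Cons}

\begin{Lem}\label{lem-fibre}
\begin{enumerate}
\item The functor $\kappa_*$ is monoidal, though possibly not symmetric monoidal.
\item An $R_\xi$-module with $\fm$-power torsion homotopy and zero fibre is zero. An object of $\cD$ all of whose fibres vanish is zero.
\item Suppose that $\pi_*M$ is finitely generated over $\pi_*R_\xi$. Then $M$ is a finite cell module, and $n_0(M)-n_1(M)$ is the Euler characteristic of $M_\eta$. If $n_1(M)=0$, then $\pi_*M$ is even and free of rank $n_0(M)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The module $\kappa$ is a homotopy associative and unital $R_\xi$-algebra \cite{Str99,Ang08}, so $\kappa_*$ is lax monoidal. The K\"unneth map is a transformation of homology theories in its first variable, and it is an isomorphism on the unit.

(2) If $M/y_i=0$, then $y_i$ acts invertibly on $\pi_*M$. So the first claim follows by induction on $d$. For the second, take a point of minimal codimension at which the stalk is nonzero; that stalk has $\fm$-power torsion homotopy.

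(3) A finite free resolution of $\pi_*M$ gives a finite cell structure. The two Euler characteristics are additive and agree on $R_\xi$. If $M/y_i$ has even homotopy, then $y_i$ is surjective on $\pi_1M$ and injective on $\pi_0M$, so $\pi_1M=0$ by Nakayama's lemma. By induction, $n_1(M)=0$ implies that $\pi_*M$ is even and that $y_1,\dots,y_d$ is a regular sequence on it. Hence it is free.
\end{proof}

The next result plays the role of Zariski's main theorem.

\begin{Prop}\label{prop-zmt}
Let $A\in\Sep(\cD)$. Then $A_\xi\simeq A'\times A''$, where $\pi_*A'$ is finitely generated over $\pi_*R_\xi$ and $A''$ has zero fibre.
\end{Prop}

\begin{proof}
Write $R=R_\xi$, and let $\widehat R$ and $\widehat A$ be the $\fm$-completions of $R$ and $A_\xi$. These are $\EE$-rings, and $\pi_*\widehat R$ is the completion of $\pi_*R$ \cite[Section 7.3]{SAG}. The algebra $\kappa_*A_\xi$ is separable by Lemma~\ref{lem-fibre}(1), so it is finite-dimensional by Lemma~\ref{lem-findim}. Apply Nakayama's lemma for complete modules to $\widehat A/(y_1,\dots,y_j)$ for $j=d-1,\dots,0$. It shows that $\pi_*\widehat A$ is finitely generated over $\pi_*\widehat R$. As this ring is regular, $\widehat A$ is a dualizable $\widehat R$-module.

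Consider the separable $\widehat R$-algebra $B=A_\xi\otimes_R\widehat R$. The map $B\to\widehat A$ is an isomorphism on fibres, hence so is $\widehat A\otimes_B\widehat A\to\widehat A$. By Lemma~\ref{lem-factor}, the latter is a map of dualizable $\widehat R$-modules, so it is an equivalence. The same lemma now shows that $\widehat A$ is a direct factor of $B$. It is cut out by an idempotent
\[
e\in\pi_0B=\pi_0A_\xi\otimes_{\pi_0R}\pi_0\widehat R .
\]

The ring $\pi_0R$ is henselian with geometrically regular formal fibres \cite[Tag 07QR]{Stacks}. Its formal fibres are therefore geometrically connected \cite[Th\'eor\`eme 18.9.1]{EGA}. So $\Spec\pi_0B\to\Spec\pi_0A_\xi$ is a faithfully flat affine map with connected fibres, and every open and closed subset of its source is pulled back from its target. Thus $e$ comes from $\pi_0A_\xi$. Let $A'$ be the corresponding factor and $A''$ its complement. Then $A'\otimes_R\widehat R\simeq\widehat A$, so $\pi_*A'$ is finitely generated by faithful flatness, and $A'$ carries the whole fibre.
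\end{proof}

\begin{Prop}\label{prop-local}
In Proposition~\ref{prop-zmt}, the algebra $A'$ is a finite product of copies of $R_\xi$.
\end{Prop}

\begin{proof}
We first show that $n_1(A')=0$. Suppose that $\xi$ is interior. By Corollary~\ref{cor-field}, the generic fibre $A'_\eta$ is even and finite \'etale over $F_\xi$, say of dimension $m$. Therefore $A'^{[m]}_\eta\neq0$ and $A'^{[m+1]}_\eta=0$. Every $x_\chi$ with $\chi\ne0$ is a unit in $\pi_*R_\xi$, so Lemma~\ref{lem-serre} gives $A'^{[m+1]}=0$. By Recollection~\ref{rec-tower},
\[
A'\otimes_{R_\xi} A'^{[m]}\simeq (A'^{[m]})^{\times m}.
\]
The module $A'^{[m]}$ is nonzero and has finitely generated homotopy, so its fibre is nonzero and finite-dimensional. Comparing the dimensions of the fibres gives $n_0(A')+n_1(A')=m$. On the other hand, $n_0(A')-n_1(A')=m$ by Lemma~\ref{lem-fibre}(3). Hence $n_1(A')=0$.

In general, $\xi$ is interior to some $\PP(H)$. Choose a subtorus $T'\subseteq T$ with $p$-torsion subgroup $H$. As a $k^{BT}$-module, $k^{BT'}$ is the quotient of $k^{BT}$ by a regular sequence of linear forms defining $\PP(H)$. After dividing by $v^{-1}$, these forms can be taken as part of the system of parameters at $\xi$. Thus the base change of $A$ along $k^{BT}\to k^{BT'}$ is a separable algebra with the same fibre at $\xi$. By the previous case, this fibre is even.

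Now $\pi_*A'$ is even and free by Lemma~\ref{lem-fibre}(3). By the K\"unneth formula, $\pi_0A'$ is a finite free separable algebra over the strictly henselian ring $\pi_0R_\xi$. It is therefore split.
\end{proof}

\begin{Rem}\label{rem-points}
For $A\in\Sep(\cD)$, put $A(\xi)=\Map(A,R_\xi)$ and $L_A=\pi_0A_\eta$. An element of $A(\xi)$ splits off a copy of $R_\xi$ from $A_\xi$. By Proposition~\ref{prop-local}, the set $A(\xi)$ is thus finite, and the fibre of $A$ at $\xi$ is the algebra of $\pi_*\kappa$-valued functions on it. Distinct elements of $A(\xi)$ have orthogonal graphs, so
\[
A(\xi)\subseteq\Hom_F(L_A,F_\xi).
\]
With Lemma~\ref{lem-fibre}(2), this has two consequences:
\begin{enumerate}
\item a map in $\Sep(\cD)$ is an equivalence if it induces a bijection on $\xi$-points for all $\xi$;
\item if $A\in\Sep(\cD)$ and $A_\eta=0$, then $A=0$.
\end{enumerate}

For a germ $(U,Z)$, the base change of $U$ to $\cO^\sh_\xi$ is the disjoint union of its sections and a scheme with empty closed fibre. Applying this to the neighbourhoods of $Z$ gives $\cO_Z(\xi)=Z(\xi)$ and $L_{\cO_Z}=L_Z$.
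\end{Rem}

\begin{Lem}\label{lem-idem}
For $A\in\Sep(\cD)$, the map $\Idem(A)\to\Idem(L_A)$ is bijective.
\end{Lem}

\begin{proof}
Injectivity follows by applying Remark~\ref{rem-points}(2) to the direct factors of $A$. It also holds for each algebra $A\otimes\cO_W$, with $W\to P$ separated \'etale of finite type. The assignment $W\mapsto\Idem(A\otimes\cO_W)$ is an \'etale sheaf with stalks $\Idem(A_\xi)$.

Let $e\in\Idem(L_A)$. Since extensions of $e$ are unique, there is a largest open set $V\subseteq P$ over which $e$ extends, and $V$ is nonempty. Suppose $V\ne P$, and let $\xi$ lie over a generic point of the complement. Write $A_\xi\simeq R_\xi^{\times m}\times A''$ as above. The generic idempotent $e$ clearly extends over $R_\xi^{\times m}$.

The punctured spectrum of $\cO^\sh_\xi$ maps into $V$. So the fibre of the map $A''\to A''\otimes\cO_V$ has $\fm$-power torsion homotopy, and $\kappa_*$ vanishes on it. This map is thus an equivalence, and $e$ extends over $A''$ as well. It follows that $e$ extends over a connected \'etale neighbourhood $W$ of $\xi$. The two pullbacks of this extension to $W\times_PW$ agree generically, hence they agree. So the extension descends to the image of $W$, contradicting the maximality of $V$.
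\end{proof}

\begin{Thm}\label{thm-torus}
The functor $Z\mapsto\cO_Z$ is an equivalence $\Germ(\PP(E))^\op\simeq\Sep(\cD)$.
\end{Thm}

\begin{proof}
Let $A,B\in\Sep(\cD)$. We claim that maps $B\to A$ correspond bijectively to $F$-algebra maps $f\colon L_B\to L_A$ with $f^*A(\xi)\subseteq B(\xi)$ for all $\xi$.

If two maps agree on $L_B$, then the factor of $A$ on which they differ vanishes generically, so it is zero. Conversely, given $f$, the idempotent of its graph in $L_B\otimes_FL_A$ extends to $B\otimes A$ by Lemma~\ref{lem-idem}. Let $C$ be the corresponding factor. Then
\[
C(\xi)=\{(b,a)\in B(\xi)\times A(\xi)\mid b=f^*a\},
\]
which projects bijectively onto $A(\xi)$. Hence $A\to C$ is an equivalence, and $B\to C\simeq A$ induces $f$. This proves the claim.

Comparing with Lemma~\ref{lem-germs}(1) shows that the functor is fully faithful. Given $A$, the sets $A(\xi)$ satisfy the hypotheses of Lemma~\ref{lem-germs}(2), because maps between strict henselizations over $P$ lift uniquely to the rings $R_\xi$. We obtain a germ $Z$ with $L_Z=L_A$ and $Z(\xi)=A(\xi)$. The claim then gives $A\simeq\cO_Z$.
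\end{proof}

\section{Monodromy}\label{sec-monodromy}

\begin{Cons}
Each $g\in E$ acts on every $kE$-module by a module automorphism. This defines a symmetric monoidal automorphism of the identity functor of $\cT_E$. The resulting action of $E$ on $A\in\Sep(\cT_E)$ is the \emph{monodromy}. It commutes with all algebra maps and is compatible with restriction.

We say that $A$ is \emph{pure of type $H$} if $H$ acts trivially and $A_{g=\mathrm{id}}=0$ for all $g\notin H$. By Recollection~\ref{rec-equalizer}, every $A$ is uniquely a product of pure algebras, one for each $H\subseteq E$. We write $A^\triv$ for the factor of type $E$. Any map from $A$ to an algebra of type $E$ factors uniquely through $A^\triv$. If $A$ is pure of type $H$, then $\res_KA$ is pure of type $H\cap K$.
\end{Cons}

\begin{Prop}\label{prop-trivial}
The functor $Z\mapsto\cB_Z$ is an anti-equivalence from $\Germ(\PP(E))$ onto the full subcategory of $\Sep(\cT_E)$ on the algebras with trivial monodromy.
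\end{Prop}

\begin{proof}
By Recollections~\ref{rec-sep} and~\ref{rec-torus}, we have $\Sep(\cD)\simeq\Sep(\cT_E)^{h\overline T}$. The group $\overline T$ is connected and $\Sep(\cT_E)$ is an ordinary category. So the homotopy fixed points form the full subcategory of objects on which $\pi_1\overline T$ acts trivially. The action of $\overline T$ on $BE$ induces the boundary map $\pi_1\overline T\to E$, which is surjective, and a loop acts by the monodromy of its image. Now apply Theorem~\ref{thm-torus}.
\end{proof}

\begin{Prop}\label{prop-generic}
If $A\in\Sep(\cT_E)$ is pure of type $H\neq E$, then $A_\eta=0$.
\end{Prop}

\begin{proof}
Replace $A$ by $A_\eta$, and put $R=(k^{BT})_\eta$ and $B=(k^{BE})_\eta$. Choose $\chi\ne0$ with $\chi|_H=0$. Let $w\in H^1(\overline T;k)$ be the class of the composite $\pi_1\overline T\to E\to\Fp$. By \eqref{eq-galois}, we have $B\otimes_RB\simeq B^{\overline T}$. The action map $\overline T\times BE\to BE$ pulls $u_\chi$ back to $w+u_\chi$. So this equivalence identifies $u_\chi\otimes1-1\otimes u_\chi$ with $w$, up to sign.

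Since $\overline T$ is a finite complex, $\Mod(B^{\overline T})$ is a full symmetric monoidal subcategory of $\Fun(\overline T,\Mod(B))$. Thus $A\otimes_RA$ is the limit of a local system of algebras on $\overline T$. Its value at the base point is $A\otimes_BA$, and $\pi_1\overline T$ acts through the monodromy of the first factor.

For $g\in E/H$, let $e_g\in\Idem(A\otimes_BA)$ be the graph of $g$. By purity, these idempotents are pairwise orthogonal. The group $\pi_1\overline T$ permutes them through the regular action of $E/H$. Their sum is invariant, so it defines an idempotent $e$ of $A\otimes_RA$, which maps to $1$ under multiplication. The $e_g$ also define an equivariant algebra map
\[
\textstyle\prod_{E/H}k\longrightarrow e\,(A\otimes_BA).
\]
Its source is separable, so by Recollection~\ref{rec-sep} it is a map of local systems of algebras. Passing to limits shows that $k^{\overline T}\to e(A\otimes_RA)$ factors through the cochains on the $E/H$-cover of $\overline T$. The class $w$ vanishes on that cover, and therefore
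\[
e\,(u_\chi\otimes1-1\otimes u_\chi)=0\quad\text{in}\quad\pi_*(A\otimes_RA)=\pi_*A\otimes_{\pi_*R}\pi_*A .
\]
Here the K\"unneth formula holds because $\pi_*R$ is a graded field.

By Lemma~\ref{lem-parity}, $u_\chi=0$ in $\pi_*A$. Hence $x_\chi=\beta P^0u_\chi=0$ in $\pi_*A$. But $x_\chi$ is a unit in $\pi_*B$, so $A=0$.
\end{proof}

\begin{Cor}\label{cor-nilpotent}
If $A\in\Sep(\cT_E)$ is pure of type $H$, then $A$ lies in the thick subcategory generated by $A\otimes k(E/H)$. In particular, the map $A\to(A\otimes k(E/H))^{hE/H}$ is an equivalence.
\end{Cor}

\begin{proof}
Let $\chi|_H=0$, and consider the restriction of $A[x_\chi^{-1}]$ to a subgroup $K$. If $K\subseteq H$, it is zero, because $x_\chi$ restricts to zero. Otherwise it vanishes generically, by Proposition~\ref{prop-generic} applied to $\res_KA$. Corollary~\ref{cor-detect} gives $A[x_\chi^{-1}]=0$, so $x_\chi$ is nilpotent in $\pi_*A$.

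Let $\chi_1,\dots,\chi_c$ be a basis of the characters of $E/H$. For large $N$, the object $A$ is a retract of $A\otimes\bigotimes_i\unit/x_{\chi_i}^N$. By Recollection~\ref{rec-stmod}, this lies in the thick subcategory generated by $A\otimes k(E/H)$. For the last claim, the objects $M$ with $M\simeq(M\otimes k(E/H))^{hE/H}$ form a thick subcategory, and it contains all multiples of $k(E/H)$.
\end{proof}

For $A\in\Sep(\cT_E)$ and $H\subseteq E$, Proposition~\ref{prop-trivial} provides a germ $Z_H(A)$ over $\PP(H)$ with
\[
\cB_{Z_H(A)}\simeq(\res_HA)^\triv .
\]
The monodromy of $A$ induces an action of $E/H$ on $Z_H(A)$. If $A$ is pure of type $H$, this action is free.

\begin{Prop}\label{prop-hom}
Let $A,B\in\Sep(\cT_E)$, with $A$ pure of type $H$. Then maps $B\to A$ correspond bijectively to $E/H$-equivariant morphisms $Z_H(A)\to Z_H(B)$.
\end{Prop}

\begin{proof}
The algebra $A\otimes k(E/H)$ is coinduced from $\res_HA$. So Corollary~\ref{cor-nilpotent} gives
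\[
\Map(B,A)\simeq\Map(\res_HB,\res_HA)^{hE/H}.
\]
These mapping spaces are discrete, so homotopy fixed points are fixed points. As $\res_HA$ has trivial monodromy, we may replace $\res_HB$ by $(\res_HB)^\triv$. Now apply Proposition~\ref{prop-trivial}.
\end{proof}

\begin{Prop}\label{prop-twist}
Let $Y$ be a germ over $\PP(H)$ with a free action of $C=E/H$. Then there is an algebra $A\in\Sep(\cT_E)$, pure of type $H$, with $Z_H(A)\cong Y$ equivariantly.
\end{Prop}

\begin{proof}
A splitting $E\cong H\times C$ gives a linear projection $\PP(E)\setminus\PP(C)\to\PP(H)$, which is the identity on $\PP(H)$. Pulling back along it gives a germ $\widetilde Y$ over $\PP(E)$, with a free $C$-action, whose restriction to $\PP(H)$ is $Y$.

By the proof of Lemma~\ref{lem-germs}, we can represent $\widetilde Y$ by an open subset $U$ of the normalization of $\PP(E)$ in $L_{\widetilde Y}$. We may choose $U$ to be $C$-stable with free action. As $U$ is quasi-projective, the quotient $U/C$ exists, and $U\to U/C$ is a finite \'etale $C$-torsor. Let $\overline Y=\widetilde Y/C$. Then $\cB_{\overline Y}\to\cB_{\widetilde Y}$ is a faithful $C$-Galois extension, as one checks on a finite affine cover of $U/C$.

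Let $c\in C$ act on $\cB_{\widetilde Y}\otimes k(C)$ by $c^{-1}\otimes c$, where the second action is the monodromy. By Galois descent and Recollection~\ref{rec-sep},
\[
A=(\cB_{\widetilde Y}\otimes k(C))^{hC}
\]
is separable over $\cB_{\overline Y}$, and hence separable. Its base change to $\cB_{\widetilde Y}$ is $\cB_{\widetilde Y}\otimes k(C)$, which is pure of type $H$. This base change is conservative, so $A$ is pure of type $H$.

Restriction to $H$ preserves limits and splits $k(C)$. Thus $\res_HA\simeq(\prod_C\cB_Y)^{hC}\simeq\cB_Y$. The monodromy of $c$ acts on $A$ as $1\otimes c$, which agrees with $c\otimes1$ on the fixed points. So the induced action on $Y$ is the given one.
\end{proof}

Propositions~\ref{prop-hom} and~\ref{prop-twist} together prove Theorem~\ref{thmC}.

\section{Descent}\label{sec-descent}

Let $G$ be a group. If $E,E'\subseteq G$ are elementary abelian $p$-subgroups and $gEg^{-1}\subseteq E'$, then conjugation induces a linear embedding $c_g\colon\PP(E)\to\PP(E')$.

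\begin{Def}\label{def-system}
A \emph{$G$-system} $Z$ consists of a germ $Z_E\in\Germ(\PP(E))$ for each elementary abelian $p$-subgroup $E\subseteq G$, together with morphisms $\theta_g\colon c_g^*Z_{E'}\to Z_E$ whenever $gEg^{-1}\subseteq E'$, such that:
\begin{enumerate}
\item $\theta_{g'g}=\theta_g\circ c_g^*\theta_{g'}$, and $\theta_g$ is the identity of $Z_E$ when $E'=E$ and $g\in E$;
\item for $E\subseteq E'$, the morphism $\theta_1$ identifies $Z_{E'}|_{\PP(E)}$ with the fixed locus $(Z_E)^{E'}$.
\end{enumerate}
In (2) we use the action of $C_G(E)/E$ on $Z_E$ provided by (1). Morphisms of $G$-systems are families of morphisms of germs that commute with the $\theta_g$. We write $\Sys(G)$ for the resulting category.
\end{Def}

\begin{Exa}
A finite $G$-set $X$ gives the system $Z_E=X^E\times\PP(E)$. Under the functor below, it corresponds to $k(X)$.
\end{Exa}

\begin{Cons}\label{cons-Phi}
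Let $G$ be an $\mathrm H\Phi_k$-group and $A\in\Sep(\StMod(kG))$. Define $Z_E(A)$ by $\cB_{Z_E(A)}\simeq(\res_EA)^\triv$. If $gEg^{-1}\subseteq E'$, the action of $g$ is an equivalence $\res_EA\simeq c_g^*\res_{E'}A$. It induces a projection
\[
(\res_EA)^\triv\longrightarrow c_g^*\bigl((\res_{E'}A)^\triv\bigr)
\]
onto a direct factor, and hence a morphism $\theta_g$.

Condition (1) holds because $E$ acts trivially on $(\res_EA)^\triv$. Condition (2) holds because both sides correspond to the factor of $\res_EA$ on which all of $E'$ acts trivially. We obtain a functor
\[
Z_\bullet\colon\Sep(\StMod(kG))^\op\longrightarrow\Sys(G),
\]
compatible with restriction and conjugation. It sends finite products to disjoint unions and tensor products to products, both formed separately at each $E$.
\end{Cons}

\begin{Thm}\label{thm-main}
For every $\mathrm H\Phi_k$-group $G$, the functor $Z_\bullet$ is an equivalence.
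\end{Thm}

\begin{proof}
Suppose first that $G=E$ is elementary abelian. Let $Y$ be a germ over $\PP(H)$ with a free $E/H$-action. Define a system $\langle Y\rangle$ by $\langle Y\rangle_K=Y|_{\PP(K)}$ for $K\subseteq H$, and $\langle Y\rangle_K=\emptyset$ otherwise. For any system $Z$, morphisms $\langle Y\rangle\to Z$ are the same as equivariant morphisms $Y\to Z_H$.

Let $Z_H^\circ\subseteq Z_H$ be the open and closed part on which $E/H$ acts freely. By condition (2), the part of $Z_K$ with stabilizer exactly $H$ is $Z_H^\circ|_{\PP(K)}$. Hence
\[
Z\cong\textstyle\coprod_{H\subseteq E}\langle Z_H^\circ\rangle .
\]
On the other side, every separable algebra is a finite product of pure ones, and $Z_\bullet(A)=\langle Z_H(A)\rangle$ if $A$ is pure of type $H$. So $Z_\bullet$ is fully faithful by Proposition~\ref{prop-hom}, and essentially surjective by Proposition~\ref{prop-twist}.

Now let $G$ be an arbitrary $\mathrm H\Phi_k$-group, and let $\Orb$ be its orbit category on the elementary abelian $p$-subgroups. By \cite[Theorem B and Section 7.1]{GP26}, restriction induces a symmetric monoidal equivalence
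\[
\StMod(kG)\simeq\lim_{G/E\in\Orb^\op}\StMod(kE).
\]
By Recollection~\ref{rec-sep} and the first case, $\Sep(\StMod(kG))^\op$ is then the limit of the categories $\Sys(E)$.

It remains to identify this limit with $\Sys(G)$. Data satisfying condition (1) are the lax sections over $\Orb$ of the functor $G/E\mapsto\Germ(\PP(E))$. The category $\Orb$ is the colimit of its slices $\Orb_{/(G/E)}$, and each slice is the orbit category of $E$. So a lax section over $\Orb$ is the same as a compatible family of lax sections over the slices. Each instance of condition (2) involves only the slice over $G/E'$. The claim follows.
\end{proof}

\section{Applications}\label{sec-app}

In this section $G$ is an $\mathrm H\Phi_k$-group. We begin by reading off some properties of an algebra from its system.

\begin{Cor}\label{cor-dictionary}
Let $A\in\Sep(\StMod(kG))$ correspond to the system $Z$.
\begin{enumerate}
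\item The degree of $A$ is the supremum of the generic degrees of the $Z_E$. It is finite if $G$ has finitely many conjugacy classes of elementary abelian $p$-subgroups.
\item The algebra $A$ is idempotent if and only if each $Z_E$ is a generization-closed subset of $\PP(E)$.
\item The algebra $A$ is dualizable if and only if each $Z_E$ is finite \'etale over $\PP(E)$.
\end{enumerate}
\end{Cor}

\begin{proof}
The system of $A^{[n]}$ consists of the $n$-tuples of distinct points in the $Z_E$, and a germ is empty exactly when its generic fibre is. This gives (1). An algebra is idempotent if and only if it has degree at most one, which gives (2).

For (3) we may assume $G=E$, since dualizability in a limit is detected componentwise. Suppose that $A$ is dualizable. Then so is each $\cB_{Z_H}$. The algebra $\cO_{Z_H}$ is a retract of $\cB_{Z_H}$ over the corresponding torus, so it is dualizable too. The factor $A''$ of Proposition~\ref{prop-zmt} for $\cO_{Z_H}$ is then dualizable with zero fibre, so it vanishes. Hence $Z_H(\xi)$ has the generic cardinality for all $\xi$. This means that $Z_H$ is the whole normalization and is \'etale.

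Conversely, suppose that all $Z_H$ are finite \'etale. We may assume that $A$ is pure of type $H$. Then $\res_HA$ is compact, and so is its coinduction $A\otimes k(E/H)$. By Corollary~\ref{cor-nilpotent}, $A$ is compact.
\end{proof}

Part (2) classifies the smashing localizations of $\StMod(kG)$. For finite groups it recovers the classification in \cite{BIK11}.

\begin{Exa}
Suppose that $G$ has $p$-rank one and that $k$ is separably closed. For $E$ of order $p$ we have $\PP(E)=\Spec k$, so a germ is a finite set. Therefore every separable commutative algebra is dualizable, and
\[
\Sep(\StMod(kG))^\op\simeq\prod_{(E)}\{\text{finite }N_G(E)/E\text{-sets}\},
\]
where the product runs over the conjugacy classes of subgroups of order $p$.

For $G=\mathrm{SL}_2(\mathbb Z)$ we obtain the finite $\mathrm{PSL}_2(\mathbb Z)$-sets if $p=2$, and the finite $C_2$-sets if $p=3$. For $G=\mathbb Z/p^\infty$ we obtain the finite sets. So the lists in \cite[Section 10]{GP26} remain complete when the hypotheses of dualizability and finite degree are dropped.
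\end{Exa}

\begin{Exa}\label{ex-exotic}
Let $E$ have rank three, and let $H\subseteq E$ have rank two. Choose an affine line $\Spec k[t]\subseteq\PP(H)$. Let $Y$ be its Artin--Schreier cover $y^p-y=t$, on which $E/H\cong\Fp$ acts by translation. Let $A$ be the corresponding algebra. It is indecomposable and pure of type $H$. Since $Y$ is connected, there is no equivariant map $Y\to E/H$. Hence there is no algebra map $k(E/H)\to A$.

Consider the following property of a separable algebra: each indecomposable factor receives a map from $k(E/K)$, where $K$ is the type of that factor. It holds for permutation algebras and for the algebras $\cB_Z$. It is preserved by finite products, direct factors and smashing localizations. It is also preserved by tensor products, since $k(E/K)\otimes k(E/K')$ is a product of copies of $k(E/(K\cap K'))$. The algebra $A$ does not have this property, so it cannot be obtained from the evident examples by these operations.
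\end{Exa}

We next consider the homotopy category of projective modules. For $G$ of type $\Phi_k$, this is a symmetric monoidal category satisfying descent to the elementary abelian $p$-subgroups, and its acyclic complexes form $\StMod(kG)$ \cite[Sections 4 and 7.1]{GP26}. By descent, a finite \'etale $k$-algebra $L$ with an action of $G$ defines a dualizable separable algebra in it.

\begin{Prop}
Let $G$ be of type $\Phi_k$. Every separable commutative algebra in $\mathbf K(\Proj(kG))$ decomposes uniquely as $L\times A'$, where $L$ is a finite \'etale $k$-algebra with a $G$-action and $A'\in\Sep(\StMod(kG))$.
\end{Prop}

\begin{proof}
In any such decomposition, $A'$ is the largest acyclic direct factor, because the nonzero factors of $L$ are not acyclic. So the decomposition is unique and compatible with restriction, and by descent we may assume $G=E$.

Let $q\colon\mathbf K(\Proj(kE))\to\mathbf D(kE)$ be the canonical functor, with right adjoint $q_*$. The unit $M\to q_*qM$ is an equivalence for compact $M$. Given a separable algebra $A$, the cohomology of $qA$ is a separable graded $k$-algebra. By Lemmas~\ref{lem-findim} and~\ref{lem-parity}, it is finite-dimensional and even. It is then reduced, so it is a finite \'etale algebra $L$ concentrated in degree zero.

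We obtain an algebra map $A\to q_*qA\simeq L$, which $q$ inverts. By Lemma~\ref{lem-factor}, $L\otimes_AL\to L$ is a map of compact objects. It is inverted by $q$, so it is an equivalence. Hence $L$ is a direct factor of $A$, and the complementary factor is acyclic.
\end{proof}

Our arguments do not cover the third category for which descent is proved in \cite{GP26}.

\begin{question}\label{question}
What are the separable commutative algebras in the big derived category of permutation modules $\mathbf{DPerm}^{\mathrm{fin}}(G,k)$? Are they again described by systems of \'etale germs with monodromy?
\end{question}

\end{document}
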